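\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\Bo}{\mathbf{B}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\hs}{h_{\mathrm{sep}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vect}{vec}
\DeclareMathOperator{\re}{Re}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
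\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem*{physical}{Physical example}
\numberwithin{equation}{section}

\title{Approximate quantum Markov chains\\ and encoded subsystems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a robust form of the structure theorem for quantum Markov chains. Suppose that a tripartite state satisfies $I(A{:}C|B)\le\varepsilon^{18}/(1+S(B))^{8}$. Then channels acting on $B$ convert it to an exact Markov chain and back with error $O(\varepsilon)$. If $B$ is extended by a suitable uncorrelated system, the state itself is close to an exact Markov chain, with an error that vanishes as $\varepsilon\to0$. The constants are universal, so the required precision is polynomial in the number of qubits in $B$. Some polynomial dependence is necessary. As a consequence, information that is almost preserved by a quantum channel is held, up to the same kind of extension, in an approximately correctable $C^*$ algebra. This gives an encoding--decoding description of the late-time dynamics of every channel, with no assumption of approximate idempotence or separation of time scales.
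\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\paragraph*{Notation used throughout.}
All Hilbert spaces are finite-dimensional, and a system is identified with its space. Identity factors are often omitted. Entropy $S$, mutual information, and conditional mutual information $I(A{:}C|B)=S(AB)+S(BC)-S(B)-S(ABC)$ use natural logarithms. The trace, Hilbert--Schmidt, and diamond norms are $\|\cdot\|_1$, $\|\cdot\|_2$, and $\|\cdot\|_\Diamond$. Constants in $O(\cdot)$ are universal unless stated otherwise. States are compared by the Bures metric,
\[
d(\rho,\sigma)=\sqrt{2-2F(\rho,\sigma)},\qquad F(\rho,\sigma)=\|\rho^{1/2}\sigma^{1/2}\|_1 .
\]
It does not increase under channels, and $\|\rho-\sigma\|_1\le2d(\rho,\sigma)$. By Uhlmann's theorem, $d$ is the least distance between purifying vectors, and every extension of $\sigma$ to a larger system is at distance $d(\rho,\sigma)$ from some extension of $\rho$. These and other standard facts can be found in~\cite{Watrous}.

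\section{Motivation: Is preserved information always encoded?}\label{sec_motivation}

A noisy system may remember something about its past for a long time. The usual explanation is that it contains a logical subsystem on which the noise acts trivially. We ask whether this explanation is always available. The same question arises for equilibrium states: if a region shields its interior from the exterior, one would like to divide it into an inner part, an outer part, and some classical data common to both. For exact preservation and exact shielding the answers are known, and we recall them first.

\subsection{Exact Markov chains and exact encodings}

A state $\mu$ on $ABC$ is a \emph{Markov chain} if $I(A{:}C|B)=0$. Hayden, Jozsa, Petz, and Winter~\cite{HJPW}, building on work of Koashi and Imoto~\cite{KI}, showed that this holds if and only if
\begin{equation}\label{Markov}
B=\bigoplus_j\calL_j\otimes\calR_j,\qquad
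\mu=\bigoplus_j p_j\,\alpha_j\otimes\beta_j,
\end{equation}
where $(p_j)$ is a probability distribution, $\alpha_j$ is a state on $A\calL_j$, and $\beta_j$ is a state on $\calR_jC$. In particular, $\mu_{AC}$ is separable.

Now let $\rho$ be a state of a system $B$ and a reference $R$, and let $T\colon B\to\wt B$ be a channel with environment $E$. The information about $R$ that $T$ loses is
\begin{equation}\label{loss}
I(R{:}B)_\rho-I(R{:}\wt B)_{T(\rho)}=I(R{:}E|\wt B).
\end{equation}
If it vanishes, \eqref{Markov} supplies a logical algebra $\calA=\bigoplus_j\Bo(\calL_j)$ and channels $\Enc$ and $\Dec$ such that $\Dec\,T\,\Enc=1$ and $\rho$ lies in the image of $\Enc$.

\subsection{The approximate problem}

Kitaev~\cite{Kitaev} recovered a logical algebra from any channel with $\|T^2-T\|_\Diamond\le\eta$, with $O(\eta)$ accuracy independent of the dimension. His hypothesis says that after one step, everything has either decayed or become almost stationary. A general channel has no such separation of time scales. What every channel on $n$ qubits does have is a small loss \eqref{loss} at a typical late step, because the losses over all steps add up to at most $2n\ln2$. To use this fact, one needs a version of \eqref{Markov} for small $I(A{:}C|B)$.

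Here the Fawzi--Renner theorem~\cite{FR} is the standard tool. For any state $\tau$ on $RPQ$, it gives a channel $\Gamma\colon P\to PQ$ such that $-2\ln F(\Gamma(\tau_{RP}),\tau)\le I(R{:}Q|P)$, and hence
\begin{equation}\label{FR}
d\bigl(\Gamma(\tau_{RP}),\,\tau\bigr)\le\sqrt{I(R{:}Q|P)}.
\end{equation}
But a recovery channel provides neither a subsystem nor a classical variable. The robustness of \eqref{Markov} itself was investigated by Ibinson, Linden, and Winter~\cite{ILW}, who showed that the classical relation between conditional mutual information and the distance to Markov chains fails. The next example, due to Christandl, Schuch, and Winter~\cite{CSW}, excludes any bound in terms of $I(A{:}C|B)$ alone.

\begin{Example}\label{ex_antisym}
Take the maximally mixed state on the antisymmetric subspace of $(\CC^{2k+2})^{\otimes(k+2)}$. Let $A$ and $C$ be two of the particles and $B$ the remaining $k$. Any $r$ particles have entropy $\ln\binom{2k+2}{r}$, so
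\[
I(A{:}C|B)=2\ln\frac{k+2}{k+1}\le\frac{2}{k+1},\qquad S(B)\le(2k+2)\ln2 .
\]
The state of $AC$ is antisymmetric, whereas a separable state has weight at most $1/2$ on the antisymmetric subspace. Thus the fidelity with any Markov chain is at most $2^{-1/2}$, whatever is done to $B$.
\end{Example}

The positive results known to us depend strongly on the dimensions. Brand\~ao, Christandl, and Yard~\cite{BCY} and Li and Winter~\cite{LiW} bound the trace distance from $\rho_{AC}$ to separable states with factors polynomial in the dimensions of $A$ and $C$, hence exponential in the number of qubits. Salzmann, Bergh, and Datta~\cite{SBD} obtain closeness to a Markov chain by compactness, with an unspecified dependence on the dimension. We will show that the structure \eqref{Markov} is present as soon as $I(A{:}C|B)$ is below a fixed inverse power of $1+S(B)$. Example~\ref{ex_antisym} shows that this power cannot be less than $1$.

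\begin{physical}
Consider $n$ spins on a lattice of any dimension, in a state with Markov length $\xi$. By this we mean that $I(A{:}C|B)\le n^{O(1)}e^{-r/\xi}$ whenever $B$ is a shield of width $r$ between $A$ and $C$. A theorem that loses a factor exponential in the number of spins is of no use for large regions. The theorem below applies to shields of width $r=O(\xi\ln(n/\eps))$, whatever the shapes and sizes of $A$ and $C$.
\end{physical}

\section{Main theorems and the plan of the proof}\label{sec_main}

A \emph{spectator} is an additional system $G$ in a fixed state $\gamma$, uncorrelated with everything else. For $0<\eps\le1/2$, we put
\begin{equation}
\lambda=\bigl(\ln(1/\eps)\bigr)^{-1/12}.
\end{equation}

\begin{Theorem}\label{th_main}
Let $\rho$ be a state on $ABC$ such that
\begin{equation}\label{hyp}
I(A{:}C|B)\le\frac{\eps^{18}}{(1+S(B))^{8}} .
\end{equation}
\begin{enumerate}
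\item[(a)] There are a system $\wh B$, channels $\Lambda\colon B\to\wh B$ and $\Lambda'\colon\wh B\to B$, and a Markov chain $\mu$ on $A\wh BC$ such that
\[
d\bigl(\Lambda(\rho),\mu\bigr)\le O(\eps),\qquad d\bigl(\rho,\Lambda'(\mu)\bigr)\le O(\eps).
\]
In particular, $\rho_{AC}$ is within $O(\eps)$ of a separable state.
\item[(b)] There are a spectator $(G,\gamma)$ and a Markov chain $\mu'$ on $A(BG)C$ such that
\[
d(\rho\otimes\gamma,\mu')\le O(\lambda^2).
\]
\end{enumerate}
\end{Theorem}

Part (b) leads to a robust Koashi--Imoto theorem. We regard a finite-dimensional $C^*$ algebra $\calA=\bigoplus_j\Bo(\calL_j)$ as a system whose states are block-diagonal density matrices.

\begin{Theorem}\label{th_code}
Let $\rho$ be a state on $RB$ and $T\colon B\to\wt B$ a channel. Suppose that the loss \eqref{loss} is at most $\eps^{18}/(1+S(\wt B))^8$. Then there are a spectator $(G,\gamma)$, a finite-dimensional $C^*$ algebra $\calA$, channels $\Enc\colon\calA\to BG$ and $\Dec\colon\wt BG\to\calA$, and a state $\alpha$ on $R\calA$ such that
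\begin{align}
\label{correctable}
\|\Dec\,(T\otimes1_G)\,\Enc-1_\calA\|_\Diamond&\le O(\lambda),\\
\label{encoded}
\|\rho\otimes\gamma-\Enc(\alpha)\|_1&\le O(\lambda).
\end{align}
\end{Theorem}

The last theorem makes no assumption about the channel, and its conclusion holds for all inputs at once.

\begin{Theorem}\label{th_dynamics}
Let $T$ be any channel on $n\ge1$ qubits, and let $N\ge(2n)^9/\eps^{18}$ be an integer. There is a system $G$ with positive semidefinite operators $\gamma_0,\dots,\gamma_{N-1}$, having orthogonal supports and total trace $1$, such that the channel
\begin{equation}
\wh T(\rho)=\sum_{t=0}^{N-1}T^t(\rho)\otimes\gamma_t
\end{equation}
has the following property. For some finite-dimensional $C^*$ algebra $\calA$, some $\Enc$ and $\Dec$ satisfying \eqref{correctable}, and some channel $\Lambda$ from the qubits to $\calA$,
\[
\|\wh T-\Enc\,\Lambda\|_\Diamond\le O(\lambda).
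\]
\end{Theorem}

So after a random time, chosen independently of the input, the system and the spectator are in a code that corrects $T$. Since one can read $t$ from $G$ and apply the remaining $N-t$ steps, $T^N$ itself approximately factors through $\calA$. If $T$ is a continuous evolution over time $\tau$, then everything that survives for time $N\tau$ is held in an algebra protected for time $\tau$.

These results have some limitations. We do not determine the best power of $S(B)$ in \eqref{hyp}, which lies between $1$ and $8$. We do not bound the size of the spectator or decide whether it can be omitted, and the logarithmic rates are not optimized. The algebra $\calA$ is not canonical. For almost-idempotent channels, the theorem of~\cite{Kitaev} remains sharper.\medskip

Here is an informal account of the proof. Two recovery maps give isometries $V$ and $W$ that act on $B$ and emit purified copies of $A$ and $C$, called $X$ and $Y$. Both preserve $\rho_B$, and they almost commute on this state. Applying them many times produces two streams, $X_1X_2\dots$ and $Y_1Y_2\dots$. Segments of the streams will play the roles of $\calL_j$ and $\calR_j$. (Repeated recovery was used in~\cite{LiW} to produce copies of one outer system. We need copies of both, together with the freedom to reorder them.)

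The main difficulty is to find the classical variable $j$. If all the $Y$'s are emitted first, the streams communicate only through $B$, so their mutual information is at most $2S(B)$, however long they are. If the emissions alternate, the joint state is exactly stationary. These two states are close. A recent multiplicativity inequality~\cite{pairing} then shows that moderately long segments of the streams are almost separable. The label $J$ of the separable decomposition is not initially accessible from $B$. However, it carries only $O(S(B))$ information about the streams. By the chain rule, a typical pair $X_iY_i$ is almost independent of $J$ given the later pairs, and likewise almost independent of the final $B$. We can therefore trade $B$ for $J$ in either direction, which proves part (a). For part (b), both trades are implemented by isometries with the help of a spectator.

\section{Analytic preliminaries}

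\begin{Lemma}\label{lem_strip}
Let $h$ be a harmonic function on $\CC$ that is bounded and nonnegative on the strip $0\le\re z\le1/2$. Suppose that $h(0)=0$, and let $a$ be the derivative of $h$ at $0$ along the real axis. Then
\begin{equation}\label{strip}
\inf_{t}h(1/2+it)\le\frac a2,\qquad h(1/4+it)\le\frac a\pi\cosh(2\pi t)\quad\text{for all real }t.
\end{equation}
\end{Lemma}

\begin{proof}
Denote the infimum by $m$. The bounded harmonic function $h(z)-2m\re z$ is nonnegative on the boundary of the strip, hence inside. Letting $z\to0$ along the real axis gives $a\ge2m$.

The map $z\mapsto e^{2\pi iz}$ turns $h$ into a bounded nonnegative harmonic function $H$ on the upper half-plane. By the Poisson formula and monotone convergence,
\[
\frac a{2\pi}=\lim_{y\to0}\frac{H(1+iy)}y=\frac1\pi\int\frac{H(u)\,du}{(u-1)^2}.
\]
Since $(u-1)^2\le(u^2+y^2)(1+y^{-2})$, we obtain
\[
H(iy)=\frac1\pi\int\frac{y\,H(u)\,du}{u^2+y^2}\le(y+y^{-1})\,\frac a{2\pi}.
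\]
For $y=e^{-2\pi t}$, this is the second inequality.
\end{proof}

We apply the lemma to the interpolating function familiar from proofs of recovery bounds~\cite{Wilde,JRSWW}. For a full-rank state $\rho$ on $ABC$, let
\begin{equation}\label{xi}
\xi(z)=\rho_{AB}^{z}\,\rho_B^{-z}\,\rho_{BC}^{z}\,\rho^{1/2-z},\qquad
h(z)=1-\re\Tr\bigl(\rho^{1/2}\xi(z)\bigr).
\end{equation}
The function $\xi$ is entire and bounded on the strip. On both boundary lines, $\|\xi(z)\|_2=1$. This is clear for $\re z=0$. For $\re z=1/2$, tracing first over $C$ gives
\[
\|\xi(z)\|_2^2=\Tr\bigl(\rho_{AB}\,\rho_B^{-z}\rho_{BC}\,\rho_B^{-\bar z}\bigr)=\Tr\rho_{AB}=1 .
\]
Hence $h\ge0$ on the strip by the maximum principle. Also $h(0)=0$, and the derivative at $0$ is
\[
a=-\Tr\rho\,(\ln\rho_{AB}-\ln\rho_B+\ln\rho_{BC}-\ln\rho)=I(A{:}C|B).
\]

\section{Two almost commuting isometries}

Let $X=A\otimes A'$ and $Y=C\otimes C'$, where a prime denotes a second copy of a space. For isometries $V\colon B\to X\otimes B$ and $W\colon B\to Y\otimes B$, both $VW$ and $WV$ are regarded as maps $B\to X\otimes Y\otimes B$.

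\begin{Proposition}\label{prop_VW}
Let $\rho$ have full rank, let $\delta>0$, and suppose that $I(A{:}C|B)\le\delta$. There are isometries $V$ and $W$ such that
\begin{equation}\label{stationary}
\Tr_X(V\rho_BV^\dag)=\Tr_Y(W\rho_BW^\dag)=\rho_B .
\end{equation}
Moreover, for every purification $\psi$ of $\rho_B$, the marginal of $VW\psi$ on $ABC$ is within $2\sqrt\delta$ of $\rho$, and
\begin{equation}\label{commute}
\|(VW-WV)\psi\|\le4\sqrt\delta .
\end{equation}
\end{Proposition}

\begin{proof}
Define $\tilde h$ by exchanging $A$ and $C$ in \eqref{xi}. By Lemma~\ref{lem_strip} applied to $h+\tilde h$, there is a point $z=1/2+it$ at which $h(z)+\tilde h(z)\le2\delta$. For $b\in B$, set
\[
Vb=\sum_a\rho_{AB}^z\rho_B^{-z}(e_a\otimes b)\otimes e_a',\qquad
Wb=\sum_c\rho_{BC}^z\rho_B^{-z}(b\otimes e_c)\otimes e_c',
\]
where the sums run over orthonormal bases of $A$ and $C$. Then $V^\dag V=\rho_B^{-\bar z}(\Tr_A\rho_{AB})\rho_B^{-z}=1$ and $\Tr_{A'}(V\rho_BV^\dag)=\rho_{AB}$. The same calculation applies to $W$, so \eqref{stationary} holds.

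The remaining assertions do not depend on the purification. Write $\vect(Z)=\sum_kZe_k\otimes e_k'$ and take $\psi=\vect(\rho_B^z)$. We have
\[
VW\psi=\vect(\rho_{AB}^z\rho_B^{-z}\rho_{BC}^z)=\vect\bigl(\xi(z)\rho^{it}\bigr).
\]
The distance from this vector to the purification $\vect(\rho^z)$ of $\rho$ is $\|\xi(z)-\rho^{1/2}\|_2=\sqrt{2h(z)}\le2\sqrt\delta$. By symmetry, $WV\psi$ is within $2\sqrt\delta$ of the same vector.
\end{proof}

Fix a purification $\psi\in B\otimes B'$. In a product of several $V$'s and $W$'s, let the $k$-th application of $V$ emit $X_k$ and the $k$-th application of $W$ emit $Y_k$. We abbreviate $X^N=X_1\cdots X_N$ and $Y^N=Y_1\cdots Y_N$. Consider two vectors on $B'X^NY^NB$,
\begin{equation}
\Psi_N=(VW)^N\psi,\qquad\Psi_N'=V^NW^N\psi,
\end{equation}
and let $\omega_N$ be the marginal of $\Psi_N$ on $X^NY^N$.

\begin{Lemma}\label{lem_streams}
Any $M$ consecutive pairs $X_kY_k$ in $\Psi_N$ are in the state $\omega_M$. Furthermore,
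\begin{equation}
S(\omega_N)\le2S(B),\qquad I(X^N{:}Y^N)_{\Psi_N'}\le2S(B),\qquad
\|\Psi_N-\Psi_N'\|\le4N^2\sqrt\delta .
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{stationary}, the state of $B$ is $\rho_B$ after every step. Later steps do not change the joint state of earlier outputs, so the first assertion follows. The entropy bound holds because $B'B$ purifies $\omega_N$. In $\Psi_N'$, all the $X$'s are produced from $B$ after $Y^N$ has been emitted. By data processing, their mutual information with $Y^N$ is at most $I(B{:}Y^N)_{W^N\psi}\le2S(B)$.

Finally, one product is turned into the other by at most $N^2$ exchanges of adjacent $V$ and $W$. In each exchange, the two factors act on a purification of $\rho_B$ and are followed by isometries. By \eqref{commute}, the vector changes by at most $4\sqrt\delta$.
\end{proof}

\section{Separability from bounded mutual information}

For a positive semidefinite operator $Z$ on $X\otimes Y$, let $\hs(Z)$ be its largest expectation value in a separable state. The dimension-free behavior of $\hs$ under tensor powers was a long-standing problem, see~\cite{LaW}. It was recently settled in~\cite{pairing}, and entropic consequences of the kind we need were developed in~\cite{CEMI}. No novelty is claimed for the statements in this section. We include short proofs to keep the argument complete.

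\begin{Lemma}\label{lem_mult}
If $Z\ge0$, then $\hs(Z^{\otimes K})\le\hs(Z^2)^{K/2}$, where the left-hand side refers to the cut between $X^K$ and $Y^K$.
\end{Lemma}

\begin{proof}
Let the left-hand side be $q$, attained on a product of unit vectors $u\otimes v$. On the space $X\otimes Y^{\otimes p}$, whose dimension we denote by $D$, let $Z_j$ be $Z$ acting on $X$ and the $j$-th copy of $Y$. The positive semidefinite operator $H=p^{-1}\sum_jZ_j^{\otimes K}$ has expectation $q$ in the vector $u\otimes v^{\otimes p}$. Thus, for independent uniform indices $j_1,\dots,j_m$,
\begin{equation}\label{moments}
q^m\le\Tr H^m=\EE\bigl(\Tr Z_{j_m}\cdots Z_{j_1}\bigr)^K
\le D^{K/2}\,\EE\|Z_{j_m}\cdots Z_{j_1}\|_2^K .
\end{equation}
Define
\[
c_p=\max_\tau\frac1p\sum_{j=1}^p\bigl(\Tr\tau Z_j^2\bigr)^{K/2},
\]
where $\tau$ runs over all states on $X\otimes Y^{\otimes p}$. For any operator $L\ne0$, the choice $\tau=LL^\dag/\|L\|_2^2$ shows that $\EE_j\|Z_jL\|_2^K\le c_p\|L\|_2^K$. Iterating this in \eqref{moments} gives $q^m\le D^Kc_p^m$ for all $m$. Hence $q\le c_p$.

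Now we use monogamy of entanglement in fixed dimensions~\cite{DPS,CKMR}: as $r\to\infty$, the averages $r^{-1}\sum_{j\le r}\tau_{XY_j}$ approach the set of separable states, uniformly in $\tau$. So for each $\kappa>0$ there is an $r$, independent of $p$ and $\tau$, such that fewer than $r$ indices satisfy $\Tr\tau Z_j^2>\hs(Z^2)+\kappa$. It follows that
\[
c_p\le\bigl(\hs(Z^2)+\kappa\bigr)^{K/2}+\frac rp\,\|Z\|^K .
\]
Let $p\to\infty$ and then $\kappa\to0$.
\end{proof}

\begin{Corollary}\label{cor_sep}
Let $\Omega$ be a state on $X^KY^K$ and $\bar\Omega=K^{-1}\sum_k\Omega_{X_kY_k}$. There is a separable state $\varsigma$ such that $d(\bar\Omega,\varsigma)^2\le2\,I(X^K{:}Y^K)/K$.
\end{Corollary}

\begin{proof}
Write $I=I(X^K{:}Y^K)$. For $Z>0$, the variational inequality $\Tr\Omega\ln L\le D(\Omega\|\tau)+\ln\Tr\tau L$, with $L=Z^{\otimes K}$ and $\tau=\Omega_{X^K}\otimes\Omega_{Y^K}$, gives
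\[
K\Tr\bar\Omega\ln Z\le I+\tfrac K2\ln\hs(Z^2)
\]
by Lemma~\ref{lem_mult}. Jensen's inequality bounds the left-hand side below by $-\frac K2\ln\Tr\bar\Omega Z^{-2}$. Therefore $\Tr(\bar\Omega Z^{-2})\,\hs(Z^2)\ge e^{-2I/K}$.

The fidelity satisfies $2F(\bar\Omega,\varsigma)=\inf_{L>0}(\Tr\bar\Omega L^{-1}+\Tr\varsigma L)$. This expression is convex in $L$ and linear in $\varsigma$. By the minimax theorem,
\[
\max_{\varsigma\text{ separable}}2F(\bar\Omega,\varsigma)
=\inf_{Z>0}\bigl(\Tr\bar\Omega Z^{-2}+\hs(Z^2)\bigr)\ge2e^{-I/K}\ge2-2I/K .\qedhere
\]
\end{proof}

\section{Proof of the main theorem, part (a)}

Both parts of Theorem~\ref{th_main} come from the next statement. It connects $\rho$ to a Markov chain by removing one subsystem and adding another, each almost conditionally independent of $AC$.

\begin{Proposition}\label{prop_core}
Suppose that $\rho$ satisfies \eqref{hyp}. There are systems $P$ and $J$, an isometry $U\colon B\to P\otimes B$, a Markov chain $\mu$ on $A(PJ)C$, and states $\tau$ on $ACPB$ and $\tau'$ on $ACPJ$ such that $\tau_{ACP}=\tau'_{ACP}$ and
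\begin{alignat}{2}
\label{core1}
d(U\rho U^\dag,\tau)&\le O(\eps),\qquad& I(AC{:}B|P)_{\tau}&\le O(\eps^2),\\
\label{core2}
d(\tau',\mu)&\le O(\eps),\qquad& I(AC{:}J|P)_{\tau'}&\le O(\eps^2).
\end{alignat}
\end{Proposition}

\begin{proof}
By continuity, we may perturb $\rho$ to a full-rank state at the cost of doubling $\eps$. Thus we assume full rank and $\eps\le1$. Let
\[
s=1+S(B),\qquad\delta=\eps^{18}/s^8,\qquad M=\lceil s/\eps^2\rceil\le2s/\eps^2,\qquad N=M^2,
\]
and take $V$ and $W$ from Proposition~\ref{prop_VW}.\medskip

\noindent\textbf{Stage 1: Separability of the streams.} Divide each stream of length $N$ into $M$ blocks of length $M$. Consider the channel that picks $k\in\{1,\dots,M\}$ uniformly and outputs the $k$-th blocks of both streams. By Lemma~\ref{lem_streams}, it takes $\Psi_N$ to $\omega_M$. It takes $\Psi_N'$ to a state within $\sqrt{4S(B)/M}$ of a separable one, by the same lemma and Corollary~\ref{cor_sep} applied to blocks. Consequently, there is a state $\varsigma=\sum_jp_j\,\alpha_j\otimes\beta_j$ on $X^M\otimes Y^M$, with finitely many terms, such that
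\[
d(\omega_M,\varsigma)\le4M^4\sqrt\delta+\sqrt{4s/M}\le64\eps+2\eps .
\]
Extend it to
\begin{equation}\label{flagged}
\hat\varsigma=\sum_jp_j\,\alpha_j\otimes|j\rangle\langle j|_J\otimes\beta_j .
\end{equation}
By Uhlmann's theorem, $\omega_M$ has an extension $\hat\omega$ on $X^MJY^M$ with $d(\hat\omega,\hat\varsigma)\le66\eps$.\medskip

\noindent\textbf{Stage 2: Choice of a pair.} We now have two extensions of $\omega_M$, namely $\Psi_M$ and $\hat\omega$. Let $P_i=X_{i+1}\cdots X_M\,Y_{i+1}\cdots Y_M$. The chain rule and Lemma~\ref{lem_streams} give
\begin{align*}
\sum_{i=1}^MI(X_iY_i{:}B|P_i)_{\Psi_M}&=I(X^MY^M{:}B)\le2S(B),\\
\sum_{i=1}^MI(X_iY_i{:}J|P_i)_{\hat\omega}&=I(X^MY^M{:}J)\le2S(\omega_M)\le4S(B).
\end{align*}
All terms are nonnegative, so for some $i$ both terms are at most $6S(B)/M\le6\eps^2$. Fix this $i$, put $P=P_i$, and identify $A$ and $C$ with the corresponding factors of $X_i$ and $Y_i$.

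Let $\tau$ be the marginal of $\Psi_M$ on $ACPB$. Let $\tau'$ and $\mu$ be the marginals of $\hat\omega$ and $\hat\varsigma$ on $ACPJ$. Clearly $\tau_{ACP}=\tau'_{ACP}$ and $d(\tau',\mu)\le66\eps$. Both bounds on conditional mutual information survive the discarding of $A'C'$. By \eqref{flagged}, $\mu$ has the form \eqref{Markov} with $\calL_j=X_{i+1}\cdots X_M$ and $\calR_j=Y_{i+1}\cdots Y_M$.

Finally, just after the $i$-th pair is emitted, the state of $ABC$ is within $2\sqrt\delta\le2\eps$ of $\rho$ by Proposition~\ref{prop_VW}. The remaining steps take this state to $\tau$. They form the isometry $U=(VW)^{M-i}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_main}(a)]
By \eqref{FR}, there are channels $\Gamma\colon P\to PB$ and $\Gamma'\colon P\to PJ$ that take $\tau_{ACP}$ to within $O(\eps)$ of $\tau$ and $\tau'$, respectively. Put $\wh B=PJ$. The channel $\Lambda$ applies $U$, discards $B$, and applies $\Gamma'$. The channel $\Lambda'$ discards $J$, applies $\Gamma$, and then applies any channel that is a left inverse of conjugation by $U$. The two bounds follow from \eqref{core1}, \eqref{core2}, and the triangle inequality.
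\end{proof}

The construction can be carried out at many cuts simultaneously, for example in parallel slabs of a spin system.

\begin{Corollary}
Let $\rho$ be a state on $B_0B_1\cdots B_{m+1}$. Suppose that \eqref{hyp} holds for $(A,B,C)=(B_{<i},B_i,B_{>i})$, $i=1,\dots,m$. Then channels acting separately on $B_1,\dots,B_m$ convert $\rho$ to and from a state that is an exact Markov chain at all $m$ cuts, with error $O(m\eps)$.
\end{Corollary}

\begin{proof}
Take $\Lambda_i$ and $\Lambda_i'$ from the preceding proof, so that $\wh B_i=\calL_i\otimes J_i\otimes\calR_i$, and let $\sigma=\Lambda_1\cdots\Lambda_m(\rho)$. For each $i$, the state $\sigma$ is within $O(\eps)$ of a state in which $J_i$ is classical and the systems on its two sides are independent given its value. Let $\Theta_i$ measure $J_i$ and prepare the corresponding conditional state of $\calR_i\calL_{i+1}J_{i+1}$ (or of $\calR_mB_{m+1}$ if $i=m$).

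Write $\sigma^{(i)}$ for the marginal on everything up to and including $J_i$, and $\sigma^{(m+1)}=\sigma$. Then $d(\Theta_i\sigma^{(i)},\sigma^{(i+1)})\le O(\eps)$. The state $\Theta_m\cdots\Theta_1\sigma^{(1)}$ is therefore within $O(m\eps)$ of $\sigma$, and it is Markov at every cut by construction. For the reverse conversion, each $\Lambda_i'\Lambda_i$ moves $\rho$ by $O(\eps)$, so their product moves it by $O(m\eps)$.
\end{proof}

\section{Extension by a spectator}

Call states on $R\otimes\calH_0$ and $R\otimes\calH_1$ \emph{$\kappa$-equivalent} if some isometries of $\calH_0$ and $\calH_1$ into a common space bring them within distance $\kappa$. This relation is preserved by adding the same spectator to both sides. It also obeys the triangle inequality, since two embeddings of a space differ by a unitary once the targets are enlarged to equal dimension.

\begin{Proposition}\label{prop_remove}
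Let $\rho$ be a state on $RPQ$ with $I(R{:}Q|P)\le\eta$, where $0<\eta\le1/2$, and let $\ell=\ln(1/\eta)$. For some spectator $(G,\gamma)$, the states $\rho\otimes\gamma$ and $\rho_{RP}\otimes\gamma$ are $O(\ell^{-1/6})$-equivalent.
\end{Proposition}

This is a single-copy relative of conditional decoupling~\cite{BBMW}, and the spectator acts much like an embezzling state~\cite{vDH}. The idea of assembling a unitary from many approximate intertwiners goes back to Haagerup~\cite{Haagerup}. We assemble it by the free central limit theorem, proved by counting pairings as in~\cite{Speicher}.

We may assume that $\ell$ is large. After an arbitrarily small perturbation, $\rho$ has full rank and $I(R{:}Q|P)\le2\eta$. Write
\[
\calH_0=P\otimes Q,\qquad\calH_1=P,\qquad\rho_0=\rho,\qquad\rho_1=\rho_{RP}.
\]

\begin{Lemma}\label{lem_Kraus}
There are finitely many operators $k_a\colon\calH_0\to\calH_1$ and numbers $w_a>0$ such that
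\begin{equation}\label{Kraus}
\sum_ak_a^\dag k_a=1,\qquad\sum_aw_a\,k_ak_a^\dag=1,\qquad
\sum_a\bigl\|k_a\rho_0^{1/2}-\sqrt{w_a}\,\rho_1^{1/2}k_a\bigr\|_2^2\le2\theta,
\end{equation}
where $0<\theta\le O(1/\ell)$.
\end{Lemma}

\begin{proof}
The operator $L(z)=\rho_P^{-z}\rho_{PQ}^z$ is a finite sum $\sum_ue^{uz}L_u$ over real frequencies $u$. We resolve these frequencies with a Gaussian filter:
\[
K(\nu)=\sum_ug(\nu-u)L_u,\qquad g(\nu)=(2\pi v)^{-1/4}e^{-\nu^2/(4v)},\qquad v=\pi^2/\ell .
\]
Let $t$ be a centered normal random variable of variance $1/(4v)$. For real $x$,
\[
\int e^{2x\nu}g(\nu-u)g(\nu-u')\,d\nu
=e^{2x^2v+x(u+u')-(u-u')^2/(8v)}
=e^{2x^2v}\,\EE\,e^{u(x-it)+u'(x+it)} .
\]
Hence any sesquilinear form $b$, scalar or operator-valued, satisfies
\begin{equation}\label{filter}
\int e^{2x\nu}\,b\bigl(K(\nu),K(\nu)\bigr)\,d\nu=e^{2x^2v}\,\EE\,b\bigl(L(x+it),L(x+it)\bigr).
\end{equation}
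Put $w(\nu)=e^{\nu-v/2}$. The operator $L(it)$ is unitary, and $\Tr_QL(z)L(z)^\dag=1_P$ if $\re z=1/2$. Taking $x=0$ and $x=1/2$ in \eqref{filter}, we get
\begin{equation}\label{int1}
\int K^\dag K\,d\nu=1,\qquad\int w\,\Tr_Q(KK^\dag)\,d\nu=1 .
\end{equation}
Next take $x=1/4$, and let $\xi$ and $h$ be given by \eqref{xi} for $(A,B,C)=(R,P,Q)$. If $\re z=1/4$, then
\[
\|\rho_1^{1/4}L(z)\rho_0^{1/4}\|_2^2=\|\xi(z)\|_2^2\ge1-2h(z),
\]
where the inequality follows by expanding $\|\xi(z)-\rho_0^{1/2}\|_2^2\ge0$. Since $\EE\cosh(2\pi t)=e^{\pi^2/(2v)}=\eta^{-1/2}$, the second bound in \eqref{strip} yields
\begin{equation}\label{int2}
\int\sqrt w\,\|\rho_1^{1/4}K\rho_0^{1/4}\|_2^2\,d\nu\ge e^{-v/8}\Bigl(1-\frac4\pi\sqrt\eta\Bigr)=:1-\theta .
\end{equation}

The integral of a function with values in a finite-dimensional real space is a finite nonnegative combination of its values. So the three integrals in \eqref{int1} and \eqref{int2} can simultaneously be replaced by sums over finitely many points $\nu_r$ with weights $c_r>0$. For $a=(r,q)$, where $q$ labels an orthonormal basis of $Q$, set $k_a=\sqrt{c_r}\,\langle q|K(\nu_r)$ and $w_a=w(\nu_r)$. The equalities in \eqref{Kraus} are then \eqref{int1}. By these equalities, the last sum in \eqref{Kraus} equals $2-2\sum_a\sqrt{w_a}\,\|\rho_1^{1/4}k_a\rho_0^{1/4}\|_2^2$, which is at most $2\theta$.
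\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_remove}]
\textbf{Stage 1: One intertwiner.} Let $G_0$ have an orthonormal basis consisting of $|0\rangle$ and the vectors $|a\rangle$. With $c=1+\sum_aw_a$, define
\[
\gamma_0=c^{-1}\Bigl(|0\rangle\langle0|+\sum_aw_a|a\rangle\langle a|\Bigr),\qquad
k=\sqrt c\,\sum_ak_a\otimes|a\rangle\langle0| .
\]
Then $H=k+k^\dag$ is a Hermitian operator on $(\calH_0\oplus\calH_1)\otimes G_0$, off-diagonal with respect to the direct sum. Relations \eqref{Kraus} become
\begin{equation}\label{H}
\Tr_{G_0}(\gamma_0H^2)=1,\qquad
\bigl\|\bigl[H,\,((\rho_0\oplus\rho_1)\otimes\gamma_0)^{1/2}\bigr]\bigr\|_2^2\le4\theta .
\end{equation}
We would like to use the sign of $H$, but most of its spectral weight may be at zero. This is corrected next.\medskip

\noindent\textbf{Stage 2: Spreading the spectrum.} Let $m\ge2$. The free product of $m$ groups of order $2$ is residually finite. Choose a finite quotient in which all nontrivial elements of word length at most $m$ stay nontrivial, and let $u_1,\dots,u_m$ represent the generators in its regular representation. These are Hermitian unitaries. A product of at most $m$ of them has normalized trace $1$ if the word is trivial in the free product, and $0$ otherwise.

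The spectator $G$ consists of $m$ copies of $G_0$, each in the state $\gamma_0$, and the regular representation in the maximally mixed state. Denote its state by $\gamma$. Let $H_j$ be $H$ acting on $\calH_0\oplus\calH_1$ and the $j$-th copy, and put
\[
\bar H=m^{-1/2}\sum_{j=1}^mH_j\otimes u_j,\qquad\Xi_i=(\rho_i\otimes\gamma)^{1/2},\qquad\Xi=\Xi_0\oplus\Xi_1 .
\]
The $u_j$ are orthogonal in the Hilbert--Schmidt inner product. Hence \eqref{H} gives
\begin{equation}\label{Hbar}
\|[\bar H,\Xi]\|_2^2\le4\theta\qquad\text{for every }m.
\end{equation}

Fix $r$ and expand $\Tr_G(\gamma\bar H^r)$ for $m\ge r$. Only trivial words in the $u_j$ contribute, and in them each index occurs an even number of times. Thus odd moments vanish. For even $r$, the words with fewer than $r/2$ distinct indices number at most a constant (depending on $r$) times $m^{r/2-1}$, so their contribution tends to zero. In the other trivial words, each index occurs twice, and the pairs form a noncrossing pairing. Such a word contains an adjacent pair $H_jH_j$, which can be replaced by $1$ using \eqref{H}, since the $j$-th copy occurs nowhere else. By induction, the word contributes $m^{-r/2}$ times the identity.

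So $\Tr_G(\gamma\bar H^r)$ converges to the identity times the number of noncrossing pairings of $r$ points. These numbers are the moments of the semicircle law on $[-2,2]$, whose density is at most $1/\pi$. Let $\kappa=\theta^{1/3}$. For large enough $m$, the spectral weight of $\bar H$ in $[-\kappa,\kappa]$ is at most $\kappa$ in both states $\rho_0\otimes\gamma$ and $\rho_1\otimes\gamma$. Fix such an $m$.\medskip

\noindent\textbf{Stage 3: The isometry.} Let $f(x)=x/\kappa$ for $|x|\le\kappa$ and $f(x)=x/|x|$ otherwise. Since $f$ is odd, $f(\bar H)$ is off-diagonal. Its blocks are a contraction $U\colon\calH_0\otimes G\to\calH_1\otimes G$ and its adjoint. In an eigenbasis of $\bar H$, one sees that $\|[f(\bar H),\Xi]\|_2\le\kappa^{-1}\|[\bar H,\Xi]\|_2$. By \eqref{Hbar} and the choice of $m$,
\[
\|U\Xi_0-\Xi_1U\|_2^2\le2\theta/\kappa^2=2\kappa,\qquad
\|U\Xi_0\|_2^2\ge1-\kappa,\qquad\|\Xi_1U\|_2^2\ge1-\kappa .
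\]
Embed both spaces in $(\calH_1\otimes G)\oplus(\calH_0\otimes G)$, using $y\mapsto(y,0)$ on $\calH_1\otimes G$ and $x\mapsto(Ux,(1-U^\dag U)^{1/2}x)$ on $\calH_0\otimes G$. The embedded states have fidelity
\[
\|\Xi_1U\Xi_0\|_1\ge\Tr(\Xi_1U\Xi_0U^\dag)
=\tfrac12\bigl(\|U\Xi_0\|_2^2+\|\Xi_1U\|_2^2-\|U\Xi_0-\Xi_1U\|_2^2\bigr)\ge1-2\kappa .
\]
Their distance is at most $2\sqrt\kappa=O(\ell^{-1/6})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_main}(b)]
We may assume that $\eps$ is small. Apply Proposition~\ref{prop_remove} to the states $\tau$ and $\tau'$ of Proposition~\ref{prop_core}, with $R=AC$ and $\eta=O(\eps^2)$. Let $(G,\gamma)$ be the product of the two spectators. In the sequence
\[
\rho\otimes\gamma,\quad\tau\otimes\gamma,\quad\tau_{ACP}\otimes\gamma,\quad\tau'\otimes\gamma,\quad\mu\otimes\gamma,
\]
neighboring states are $O(\lambda^2)$-equivalent, and hence so are the first and the last. The last is a Markov chain and remains one when its middle system is isometrically embedded. After enlarging the common space, we can identify it with $B\otimes G\otimes G'$ in such a way that the embedding of $B\otimes G$ appends a pure state of $G'$. Including $G'$ in the spectator completes the proof.
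\end{proof}

\section{Channels that almost preserve information}

\subsection{The logical algebra associated with a state}

\begin{proof}[Proof of Theorem~\ref{th_code}]
Let $V\colon B\to\wt B\otimes E$ be a Stinespring isometry of $T$. By \eqref{loss}, Theorem~\ref{th_main}(b) applies to the state $V\rho V^\dag$ on $R\wt BE$. It gives a spectator, a decomposition $\wt BG=\bigoplus_j\calL_j\otimes\calR_j$, and a state
\[
\mu=\bigoplus_jp_j\,\alpha_j\otimes\beta_j\qquad\text{with}\qquad
d\bigl(\calV(\rho\otimes\gamma),\mu\bigr)\le\kappa=O(\lambda^2).
\]
Here $\calV$ is conjugation by $V\otimes1_G$, and $\alpha_j$ and $\beta_j$ are states on $R\calL_j$ and $\calR_jE$. We may assume that $0<\kappa<1/2$.

Let $\Pi=VV^\dag\otimes1_G$, and let $\calV^-$ be a channel such that $\calV^-\calV=1$. If a state has weight at most $\kappa$ outside the image of a projection, it is within $O(\sqrt\kappa)$ in trace norm of its normalized compression to that image. Therefore,
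\begin{equation}\label{gentle}
\Tr\sigma(1-\Pi)\le\kappa\quad\Longrightarrow\quad\|\calV\calV^-(\sigma)-\sigma\|_1\le O(\sqrt\kappa),
\end{equation}
also in the presence of a reference system.

Define a positive semidefinite operator $D_j$ on $\calL_j$ by $\Tr xD_j=\Tr(x\otimes\beta_j)(1-\Pi)$. Comparing purifications, we see that
\[
\sum_jp_j\Tr\alpha_jD_j=\Tr\mu(1-\Pi)\le\kappa^2 .
\]
Let $\calL_j'\subseteq\calL_j$ be the spectral subspace on which $D_j\le\kappa$. By Markov's inequality, the state $\bigoplus_jp_j\alpha_j$ has weight at least $1-\kappa$ on $\bigoplus_j\calL_j'$. Let $\alpha$ be its normalized compression to this subspace, and put $\calA=\bigoplus_j\Bo(\calL_j')$, omitting zero summands. Define
\[
\Enc_0\Bigl(\bigoplus_jx_j\Bigr)=\bigoplus_jx_j\otimes\beta_j,\qquad\Enc=\calV^-\Enc_0 .
\]
The channel $\Dec$ measures which subspace $\calL_j'\otimes\calR_j$ contains its input and traces out $\calR_j$. On the complement of these subspaces, it outputs a fixed state.

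By construction, $\Dec\,\Tr_E\Enc_0=1_\calA$. On the other hand, $\Dec\,(T\otimes1_G)\,\Enc=\Dec\,\Tr_E\calV\calV^-\Enc_0$. Every output of $\Enc_0$ satisfies the hypothesis of \eqref{gentle}, so \eqref{correctable} follows. Finally, $\Enc_0(\alpha)$ is within $O(\sqrt\kappa)$ of $\mu$, and hence of $\calV(\rho\otimes\gamma)$. Applying $\calV^-$ gives \eqref{encoded}.
\end{proof}

\subsection{One algebra for all inputs}

\begin{proof}[Proof of Theorem~\ref{th_dynamics}]
Let $\sigma$ be an input state and $\psi_\sigma$ a purification on $RB$, where $B$ denotes the qubits. The mutual information of $T^t(\psi_\sigma)$ is nonincreasing in $t$ and lies between $0$ and $2n$. Thus, for some $t<N$, the loss at the next step is at most $2n/N\le\eps^{18}/(2n)^8$. Since $1+S(B)\le2n$, Theorem~\ref{th_code} applies to $T^t(\psi_\sigma)$.

Consider all tuples $k=(t_k,G_k,\gamma^{(k)},\calA_k,\Enc_k,\Dec_k)$ obtained in this way. Each satisfies \eqref{correctable}. Define
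\[
e_k(\sigma)=\bigl\|\bigl(1-\Enc_k\Dec_k(T\otimes1)\bigr)\bigl(T^{t_k}(\psi_\sigma)\otimes\gamma^{(k)}\bigr)\bigr\|_1 .
\]
This function is continuous and does not depend on the purification. It is also concave. Indeed, if $\sigma=\sum_ip_i\sigma_i$, a channel on the reference converts $\psi_\sigma$ to $\sum_ip_i\,\psi_{\sigma_i}\otimes|i\rangle\langle i|$, and channels do not increase the trace norm.

By \eqref{correctable} and \eqref{encoded}, there is a universal $c$ such that each $\sigma$ satisfies $e_k(\sigma)<c\lambda$ for some $k$. By compactness, finitely many tuples suffice. The minimax theorem then gives a probability distribution $(q_k)$ such that
\begin{equation}\label{minimax}
\sum_kq_k\,e_k(\sigma)\le c\lambda\qquad\text{for all }\sigma .
\end{equation}
Set
\[
G=\bigoplus_kG_k,\qquad\gamma_t=\bigoplus_{k:\,t_k=t}q_k\gamma^{(k)},\qquad\calA=\bigoplus_k\calA_k .
\]
Let $\Enc$ and $\Dec$ measure $k$ and apply $\Enc_k$ and $\Dec_k$, respectively. Inequality \eqref{correctable} holds because it holds in every summand. For $\Lambda=\Dec\,(T\otimes1_G)\,\wh T$, the trace norm of $(\wh T-\Enc\,\Lambda)(\psi_\sigma)$ equals the left-hand side of \eqref{minimax}. Its maximum over $\sigma$ is the diamond norm.
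\end{proof}

\end{document}
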